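# A simple counterexample to the Arakelyan conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Eremenko's theorem that an entire function of any order $\rho>1/2$ can have deficiencies $\delta_n\ge c^{-n}$ at prescribed points. The proof takes maxima of subharmonic functions and solves one $\bar\partial$-equation. With no extra work it gives the stronger bound $\delta_n\ge bn^{-\kappa}$.

## 1. Introduction

For a nonconstant entire function $f$ and $a\in\mathbb C$, put
$$T(r,f)=\frac1{2\pi}\int_{-\pi}^{\pi}\log^+|f(re^{i\theta})|\,d\theta,\qquad m(r,a,f)=\frac1{2\pi}\int_{-\pi}^{\pi}\log^+\frac1{|f(re^{i\theta})-a|}\,d\theta .$$
The deficiency of $a$ is $\delta(a,f)=\liminf_{r\to\infty}m(r,a,f)/T(r,f)$. From Nevanlinna theory [7] we need only the inequality $m(r,a,f)\le T(r,f)+O(1)$, a consequence of Jensen's formula.

Arakelyan [1] discovered that an entire function of finite order can have infinitely many positive deficiencies $\delta_n$. He conjectured that they always satisfy
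$$\sum_n\frac1{\log(1/\delta_n)}<\infty. \tag{1.1}$$
Weitsman [11] showed that $\sum\delta_n^{1/3}$ converges, even for meromorphic functions of finite order, and Lewis and Wu [10] lowered the exponent slightly for entire functions. Eremenko [3] disproved (1.1). For every $\rho>1/2$ and every sequence of complex numbers $a_n$, he obtained an entire function of order $\rho$ with
$$\delta(a_n,f)\ge c^{-n},\qquad n=1,2,\dots, \tag{1.2}$$
for some $c>1$. We prove the following statement.

**A.** *There is an absolute constant $\kappa>0$ with the following property. For every $\rho>1/2$ and every sequence of complex numbers $a_n$, some entire function $f$ of order $\rho$ satisfies*
$$\delta(a_n,f)\ge b\,n^{-\kappa},\qquad n=1,2,\dots, \tag{1.3}$$
*where $b\in(0,1)$ depends only on $\rho$.*

Since $n\le 2^n$, this contains (1.2) with $c=2^\kappa/b$. It also gives a negative answer to the question in [3] whether $\sum(\log(1/\delta_n))^{-1-\epsilon}$ must converge: for distinct $a_n$, even $\sum\delta(a_n,f)^{1/\kappa}$ diverges. The surveys [4] and [8, Update 1.6] record only (1.2), and (1.3) appears to be new. We do not determine the best $\kappa$.

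As in [3], the function $f$ comes from a statement of potential theory, which is proved in Section 2.

**B.** *Let $1/2<\rho\le1$. There are constants $\lambda>1$ and $\beta>0$, a continuous subharmonic function $u$ in $\mathbb C$ with $u(\lambda z)=\lambda^\rho u(z)$, and open sets $U_n$, $n\ge1$, with compact closures in $\mathbb C\setminus\{0\}$, such that:*

(i) *the sets $\lambda^jU_n$, for $n\ge1$ and $j\in\mathbb Z$, are pairwise disjoint, and $u>0$ on $\partial U_n$;*

(ii) *the sets $E_n=\{z\in\bigcup_j\lambda^jU_n: u(z)<0\}$ satisfy*
$$\int_{\{\theta:\,re^{i\theta}\in E_n\}}u(re^{i\theta})\,d\theta\le-\beta n^{-\kappa}r^\rho,\qquad r>0,$$
*where $\kappa>0$ is an absolute constant.*

To deduce **A** from **B** we use Hörmander's theorem in one variable [9, Theorem 4.4.2]. Integrals over $\mathbb C$ are taken with respect to area.

*If $u$ is continuous and subharmonic in $\mathbb C$, and $g$ is a smooth function with $\int|g|^2e^{-2u}\le1$, then the equation $\bar\partial w=g$ has a distributional solution with*
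$$\int|w|^2e^{-2u}(1+|z|^2)^{-2}\le1. \tag{1.4}$$

*Proof that* **B** *implies* **A**. Replacing $f(z)$ by $f(z^k)$ multiplies the order by $k$ and preserves the deficiencies. As $\rho/\lceil\rho\rceil\in(1/2,1]$, we may assume $\rho\le1$. We may also assume that the $a_n$ are distinct: delete repetitions, and append new values if only finitely many remain.

By (i), the set $\{z\in U_n:u(z)\le0\}$ is compact. Choose $\chi_n\in C_0^\infty(U_n)$, $0\le\chi_n\le1$, equal to $1$ in a neighborhood of it. Then $u\ge\eta_n$ on the support of $\bar\partial\chi_n$, for some $\eta_n>0$. The functions $\chi_{n,j}(z)=\chi_n(\lambda^{-j}z)$ therefore satisfy
$$\int|\bar\partial\chi_{n,j}|^2e^{-2u}\le\exp(-2\eta_n\lambda^{j\rho})\int|\bar\partial\chi_n|^2 .$$
Hence we can take $j_n$ so large that
$$|a_n|^2\sum_{j\ge j_n}\int|\bar\partial\chi_{n,j}|^2e^{-2u}\le2^{-n}$$
and that $|z|\ge n+|a_n|$ on $\lambda^jU_n$ for all $j\ge j_n$. The sum
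$$F=\sum_{n\ge1}\sum_{j\ge j_n}a_n\chi_{n,j}$$
is locally finite, and its terms have disjoint supports. So $F$ is smooth, $|F(z)|\le|z|$, and $\int|\bar\partial F|^2e^{-2u}\le1$. Let $w$ solve $\bar\partial w=\bar\partial F$ with the bound (1.4). Then $f=F-w$ is entire.

Let $D_z$ be the disc of radius $1$ centered at $z$. Since $u(\lambda z)=\lambda^\rho u(z)$ and $u$ is uniformly continuous on compact sets, $\sup_{D_z}u=u(z)+o(|z|^\rho)$ as $z\to\infty$. Thus (1.4) gives
$$\|w\|_{L^2(D_z)}\le\exp\big(u(z)+o(|z|^\rho)\big).$$
Every function $\phi$ holomorphic in $D_z$ satisfies $|\phi(z)|\le\|\phi\|_{L^2(D_z)}$, by the mean value property. Taking $\phi=f=F-w$, we get
$$T(r,f)\le(L+o(1))r^\rho,\qquad L=\sup_{z\ne0}\frac{u(z)}{|z|^\rho}\in(0,\infty). \tag{1.5}$$

Now fix $n$. If $z\in E_n$ is large, then $F=a_n$ throughout $D_z$. Taking $\phi=f-a_n=-w$, we get
$$\log|f(z)-a_n|\le u(z)+o(|z|^\rho),\qquad z\in E_n,\quad z\to\infty. \tag{1.6}$$
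In particular $f(\lambda^jz)\to a_n$ as $j\to+\infty$ for each $z\in E_n$. Since $a_1\ne a_2$, the function $f$ is not constant. Integrating (1.6) and using (ii), we find
$$m(r,a_n,f)\ge\Big(\frac{\beta n^{-\kappa}}{2\pi}-o(1)\Big)r^\rho. \tag{1.7}$$
As $m(r,a_1,f)\le T(r,f)+O(1)$, estimates (1.5) and (1.7) show that $f$ has order exactly $\rho$. They also give $\delta(a_n,f)\ge\beta n^{-\kappa}/(2\pi L)$. ∎

*Remark.* The plan of making a subharmonic function negative on self-similar, staggered rows of squares is Eremenko's [3]. He solves a Dirichlet problem in an infinitely connected domain, compares normal derivatives on the squares, and treats separately the line where they accumulate. He then reaches $f$ through the method of [2], which requires a self-similar extension, an approximation by the logarithm of the modulus of an entire function, and a quasiconformal modification.

Here the step from one scale to the next is a maximum of two functions, and the argument above replaces the whole appeal to [2]. The improvement from (1.2) to (1.3) comes from letting the recursion branch in two.

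Patching by Hörmander's theorem, with a weight built from local maxima, is a known technique; see, for example, [6]. Eremenko and Zhang [5] recently used a self-similar subharmonic function, a Cantor set with large radial projection, and a weighted $\bar\partial$-estimate to disprove a conjecture of Fuchs on $\delta(0,f'/f)$.

## 2. The example

We work in the strip $|y|<\pi$ of the variable $\zeta=x+iy=\log z$. Squares are closed and have sides parallel to the axes. For a square $Q$, let $Q^*$ be the concentric square whose side is $3/2$ times as long. Call $Q$ a *well of depth* $t>0$ for a continuous subharmonic function $u$ if
$$u\le-t\ \text{ on }Q,\qquad u\ge t\ \text{ on }\partial Q^*.$$
We first construct a chain of wells, then split one well into smaller ones, and finally iterate.

*A chain of wells.* Let $1/2<\rho\le1$, and define $s\in(0,\pi/4]$ by $2s=\pi-\pi/(2\rho)$. The function
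$$p(\zeta)=e^{\rho x}\cos\rho(\pi-|y|)=\max_\pm\, e^{\rho x}\cos\rho(\pi\pm y)$$
is subharmonic in the strip. It is negative for $|y|<2s$ and positive for $|y|>2s$. For $j\in\mathbb Z$, let $Q_j$ be the square with side $s$ and center $s(j+(-1)^ji)$, and let
$$R_j=\{\zeta:|x-js|<s,\ 0<(-1)^jy<2\}.$$
These rectangles are disjoint, $Q_j^*\subset R_j$, and $p<0$ on $Q_j$. Every vertical line meets some $Q_j$.

In each ring $R_j\setminus Q_j$, replace $p^+=\max(p,0)$ by the harmonic function with the same boundary values. The resulting function $q$ is continuous. It is subharmonic, because it is harmonic in the rings and $q\ge p^+$ with equality outside them. It vanishes on each $Q_j$. It is positive in each ring, since $p>0$ on the side $|y|=2$.

Choose $c_1>0$ so that $c_1p\le-1$ on $Q_0$, and then $c_2>0$ so that
$$u_0=c_1p+c_2q$$
is at least $1$ on $\partial Q_0^*$. The map $\zeta\mapsto\bar\zeta+s$ takes $Q_j$ to $Q_{j+1}$ and $R_j$ to $R_{j+1}$. It multiplies $p$, and hence $q$ and $u_0$, by $e^{\rho s}$. Therefore $Q_j$ is a well of depth $e^{\rho sj}$ for $u_0$.

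*Splitting a well.* Divide a square $Q$ into $11\times11$ equal cells. Its *children* are the 33 cells marked $0$, $1$ or $\times$ below.

$$\begin{array}{|ccccccccccc|}\hline
0&\cdot&0&\cdot&0&\cdot&0&\cdot&0&\cdot&0\\
\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot\\
\cdot&0&\cdot&0&\cdot&0&\cdot&0&\cdot&0&\cdot\\
\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot\\
1&\cdot&1&\cdot&1&\cdot&1&\cdot&1&\cdot&1\\
\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot\\
\cdot&1&\cdot&1&\cdot&1&\cdot&1&\cdot&1&\cdot\\
\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot\\
\times&\cdot&\times&\cdot&\times&\cdot&\times&\cdot&\times&\cdot&\times\\
\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot\\
\cdot&\times&\cdot&\times&\cdot&\times&\cdot&\times&\cdot&\times&\cdot\\ \hline
\end{array}$$

Only two features of this pattern matter:

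(a) the enlargements $C^*$ of the children $C$ are pairwise disjoint and lie in $Q^*$;

(b) a vertical line that meets $Q$ meets a child with each of the three marks.

Let $G$ be the Green function of the complement of the children, with pole at infinity, extended by zero on the children. It is continuous and subharmonic in the plane, and positive off the children. For a large constant $N$, and then a large $M>1$, the function $v_Q=NG-1$ satisfies
$$v_Q=-1\ \text{ on }C,\qquad v_Q\ge1\ \text{ on }\partial C^*,\qquad -1\le v_Q<M\ \text{ on }Q^* \tag{2.1}$$
for every child $C$. The configurations for different $Q$ are similar, so $N$ and $M$ are absolute constants.

Suppose that $Q$ is a well of depth $t$ for $u$. Replace $u$ on $Q^*$ by
$$\max\Big(u,\ \frac tM\,v_Q\Big). \tag{2.2}$$
On $\partial Q^*$ we have $tv_Q/M<t\le u$, so nothing changes near $\partial Q^*$, and the new function is continuous and subharmonic. By (2.1), it equals $-t/M$ on each child $C$ and is at least $t/M$ on $\partial C^*$. Thus *every child becomes a well of depth $t/M$.*

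*Iteration.* Put $\mathcal F_1=\{Q_j:j\in\mathbb Z\}$. Given $\mathcal F_n$, let $\mathcal F_{2n}$, $\mathcal F_{2n+1}$ and $\mathcal T_n$ consist of the children of its squares marked $0$, $1$ and $\times$, respectively. The squares of $\mathcal T_n$ are *terminal*: they are not subdivided. The $Q_j$ form generation $0$, so the squares of $\mathcal F_n$ belong to generation $\lfloor\log_2n\rfloor$. By (a), two distinct squares of the construction have disjoint enlargements unless one descends from the other. For a square $Q\subset Q_j$ of generation $k$, set
$$t_Q=e^{\rho sj}M^{-k}.$$

Obtain $u_{k+1}$ from $u_k$ by performing (2.2), with $t=t_Q$, for all nonterminal squares $Q$ of generation $k$. By induction, every square $Q$ of generation $k$ is a well of depth $t_Q$ for $u_k$. If $k\ge1$, the preceding step and (2.1) also give $u_k\ge-t_Q$ on $Q^*$. Since $t_Qv_Q/M<t_Q$ there, we obtain
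$$0\le u_{k+1}-u_k\le2t_Q\quad\text{on }Q^*.$$
Outside these enlargements $u_{k+1}=u_k$. So $u_k$ converges locally uniformly to a continuous subharmonic function $u$. Each terminal square $Q$ is a well of depth $t_Q$ for $u$, because no later step touches $Q^*$. Every step preserves the relation $u_k(\zeta+2s)=e^{2\rho s}u_k(\zeta)$, so $u$ satisfies it too.

Now regard $u$ as a function of $z=e^\zeta$, and put $\lambda=e^{2s}$. For $|\arg z|>2$, the function $u$ is a constant multiple of $\operatorname{Re}(-z)^\rho$, so it extends harmonically across the negative ray. We have $u(\lambda z)=\lambda^\rho u(z)$, and hence $u(z)\to0$ as $z\to0$. The origin is therefore a removable singularity, and with $u(0)=0$ the function is continuous and subharmonic in $\mathbb C$.

Let $U_n$ be the image under $\exp$ of the union of the interiors of the $Q^*$, taken over the finitely many $Q\in\mathcal T_n$ that lie in $Q_0\cup Q_1$. Terminal squares are wells with pairwise disjoint enlargements, which proves (i).

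To check (ii), let $r>0$ and $2^k\le n<2^{k+1}$. By (b) and induction, the line $x=\log r$ meets a square of $\mathcal F_n$, and hence a square $Q\in\mathcal T_n$. This square has generation $k+1$ and side $s\,11^{-k-1}$, and it lies in some $Q_j$ with $sj\ge\log r-s/2$. Since $u\le-t_Q$ on $\exp Q\subset E_n$, and $u<0$ on the rest of $E_n$,
$$\int_{\{\theta:\,re^{i\theta}\in E_n\}}u(re^{i\theta})\,d\theta\le-s\,11^{-k-1}t_Q\le-se^{-\rho s/2}(11M)^{-k-1}r^\rho\le-\beta n^{-\kappa}r^\rho,$$
where $\kappa=\log_2(11M)$ and $\beta=se^{-\rho s/2}/(11M)$. This proves **B**, and with it **A**. ∎
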